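\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\uu}{\mathfrak u}
\newcommand{\re}{\mathfrak e}
\newcommand{\se}{\mathsf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\pp}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\zi}{z^{\rm in}}
\newcommand{\zo}{z^{\rm out}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
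\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Reconnection of colliding strings in the Abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two straight vortex strings of the critical Abelian Higgs model in $3+1$ dimensions, colliding at a small angle and a comparably small speed, exchange partners, and that the two new strings separate for all later times. The angle and the speed are fixed, and the initial distance may be arbitrarily large. In the limit of zero thickness the solution converges, through the collision, to the reconnected Nambu--Goto worldsheet with four kinks moving at the speed of light. This establishes the intercommutation rule for cosmic strings in this regime. Along the way we show that the centered two-vortex moduli space has positive curvature, and we solve the associated scattering problem for wave maps.
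\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the critically coupled Abelian Higgs model
\begin{equation}\label{AHM}
D^\mu D_\mu\Phi+w\Phi=0,\qquad \pp^\mu F_{\mu\lambda}+(i\Phi,D_\lambda\Phi)=0,\qquad w:=\tfrac12(1-|\Phi|^2),
\end{equation}
on $\R^{1+3}$ with the metric $\mathbf m=\operatorname{diag}(-1,1,1,1)$. Here $\Phi$ is complex-valued, $A$ is a real $1$-form, $D=d-iA$, $F=dA$, and $(a,b)=\Re(a\bar b)$. We write points as $(t,x,s)$, with $x=x_1+ix_2\in\C$ and $s=x_3$. The stress tensor and the vorticity are
\begin{align*}
T_{\mu\lambda}&=(D_\mu\Phi,D_\lambda\Phi)+F_{\mu\sigma}F_\lambda{}^\sigma-\tfrac12\mathbf m_{\mu\lambda}\big((D^\sigma\Phi,D_\sigma\Phi)+\tfrac12F_{\alpha\sigma}F^{\alpha\sigma}+w^2\big),\\
\omega_{\mu\lambda}&=(iD_\mu\Phi,D_\lambda\Phi)+wF_{\mu\lambda}.
\end{align*}
Both are quadratic in $\ff:=(D\Phi,F,w)$. The first is divergence-free and the second is closed. The energy density is $e=T_{00}=\frac12|\ff|^2$.

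A \emph{straight string} is a Poincar\'e transform of the planar vortex of degree one. Thin strings are expected to obey the Nambu--Goto equation, which says that they sweep out timelike minimal surfaces. Czubak and Jerrard \cite{CJ} proved results of this kind for smooth embedded worldsheets. When two strings meet, the Nambu--Goto equation no longer determines the motion: it allows them to cross, and it also allows them to exchange partners. The theory of cosmic strings adopts the second alternative, called \emph{reconnection} or \emph{intercommutation}, as a rule. The evidence for it comes from simulations \cite{Sh,Mz} and from Manton's moduli space approximation \cite{Ma,Ru,Sa}. In particular, Hanany and Hashimoto \cite{HH} argued formally that reconnection is inevitable at small angle and small speed.

The closest rigorous work is by Geevechi and Jerrard \cite{GJ}, who build on Stuart's analysis \cite{St} of the planar problem. They construct solutions that follow a slowly varying wave map into the vortex moduli space, for a bounded interval of slow time, and they exhibit among them solutions whose vortex curves change connectivity. Their wave map stays in a compact set, so the strings are always a bounded number of core radii apart. The outcome of a collision between strings that arrive from far away is a different question. They might stay bound to each other, or a second reconnection might undo the first. We answer this question in the regime of \cite{HH}.

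Fix $\theta,v>0$ and write $\theta+iv=\delta e^{i\gamma}$. Set
\[
\zi=\theta s+ivt,\qquad \nu=\Big(\frac{1-v^2}{1+\theta^2}\Big)^{1/2},\qquad \zo=\theta\nu t+\frac{iv}{\nu}s .
\]
Let $U^\pm$ be the straight strings centered on the planes $x=\pm\zi$ and oriented by increasing $s$. They have speed $v$ and meet at $t=0$ at the angle $2\arctan\theta$. The \emph{reconnected worldsheet} is $\Sigma=\{x=\pm z^*(t,s)\}$, where
\[
z^*=\zi\ \ \text{if }t\le0,\qquad
z^*=\begin{cases}\zo&\text{if }t>0,\ |s|\le\nu t,\\ \operatorname{sgn}(s)\,\zi&\text{if }t>0,\ |s|\ge\nu t.\end{cases}
\]
For $t>0$ it describes two strings, one in $\{x_1\ge\theta\nu t\}$ and one in $\{x_1\le-\theta\nu t\}$. Each joins the lower half of one incoming string to the upper half of the other. The four kinks, at $|s|=\nu t$, travel along null rays.

\begin{definition}
Let $\tau>0$ and $\ell=|\zi(-\tau,s)|$. Smooth Cauchy data at $t=-\tau$ that satisfy the Gauss constraint are \emph{collision data} if
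\begin{enumerate}
\item[(a)] in each tube $|x\mp\zi|\le\ell/4$ there is a gauge in which $|\ff-\ff(U^\pm)|\le e^{-\ell/10}$;
\item[(b)] $|\ff|\le e^{-\ell/10}$ outside these tubes, and $\ff=0$ for $|x|\ge2\ell$.
\end{enumerate}
\end{definition}

Such data exist whenever $v\tau$ is large. One cuts $U^\pm$ off to the vacuum in $\ell/4\le|x\mp\zi|\le\ell/2$, using the gauge in which $\Phi>0$, and defines $(i\Phi,D_0\Phi)$ there by the constraint. Smooth data satisfying the constraint have a global smooth solution, unique up to gauge, with no condition at spatial infinity \cite{EM,GK}.

We compare this solution with $\Sigma$ in two ways. The location of the strings is measured by
\[
W(t,s):=\sup_{\Lip\phi\le1}\Big|\int_{\C}\phi\,\omega_{12}(t,x,s)\,dx-\pi\phi(z^*)-\pi\phi(-z^*)\Big| .
\]
In Section \ref{sec:currents} we attach to each tangent plane $\Pi$ of $\Sigma$ an \emph{excess} $\rho_\Pi\ge0$. In the rest frame of $\Pi$ it is the energy density above the Bogomolny bound. We let $\rho^*(t,x,s)$ be the excess for the tangent plane at the nearer of the points $\pm z^*(t,s)$.

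Our main result is the following.

\begin{theorem}\label{thm1}
For every $\gamma_0\in(0,\pi/4)$ there are $\delta_0,\kappa,C>0$ with the following property. Suppose that
\[
0<\delta<\delta_0,\qquad \gamma_0\le\gamma\le\tfrac\pi2-\gamma_0,\qquad \tau\ge\delta^{-1}|\log\delta|^3 .
\]
Then every solution of \eqref{AHM} with collision data at time $-\tau$ satisfies
\begin{align}
W(t,s)&\le C\big(1+\delta\max(t,0)\big)^{1-\kappa/2}&&\text{for all }t\ge-\tau,\ s\in\R,\label{main1}\\
\int_{\R^3}\rho^*\,dx\,ds&\le C\delta\,(\delta t)^{1-\kappa}&&\text{for all }t\ge\delta^{-1}|\log\delta|^6.\label{main2}
\end{align}
\end{theorem}

The reconnected strings are at distance $2\theta\nu t$, while the error in \eqref{main1} is sublinear. Thus the strings reconnect, and they remain reconnected forever.

\begin{remark}
The constants do not depend on $\tau$, and no symmetry of the data is assumed. The theorem says nothing about large angles or speeds, curved incoming strings, or non-critical coupling. Some restriction on the speed appears to be necessary, since simulations of very fast collisions show a second reconnection \cite{AP}.
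\end{remark}

The outcome of the collision is decided by the geometry of the $N$-vortex moduli space $M_N$ with its $L^2$ metric.

\begin{theorem}\label{thm:curv}
The holomorphic sectional curvature of $M_N$ is nonnegative, and it vanishes only along translations. In particular, the surface $M^0\subset M_2$ of vortex pairs with centers $\pm z$ has positive Gauss curvature.
\end{theorem}

The last assertion is familiar from the numerical work of Samols \cite{Sa}. We know of no earlier proof.

\subsection{Physical consequences}

Since $\theta$ and $v$ need not tend to zero, Theorem \ref{thm1} determines the limit of zero thickness past the collision. Let $d\sigma$ be the Lorentzian area measure of $\Sigma$. Let $\mathsf P$ be the orthogonal projection onto its tangent planes, and $\mathsf n$ its unit normal $2$-form, with $\mathsf n_{12}>0$.

\begin{theorem}\label{thm3}
Fix $\theta,v$ as in Theorem \ref{thm1}. For $\ep>0$ let $T^\ep,\omega^\ep$ belong to any solution with collision data at time $-1/\ep$. Then, as $\ep\to0$,
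\[
\ep^{-2}T^\ep(\cdot/\ep)\rightharpoonup-\pi\mathsf P\,d\sigma,\qquad \ep^{-2}\omega^\ep(\cdot/\ep)\rightharpoonup\pi\mathsf n\,d\sigma
\]
as measures on $(-1,\infty)\times\R^3$. The same holds on $(0,\infty)\times\R^3$ for the rescalings of any one solution in Theorem \ref{thm1}.
\end{theorem}

So the field equations select the reconnected solution of the Nambu--Goto equation, although the crossing solution is the smooth one. No energy is lost to radiation at leading order.

\subsection{Notation}

Constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\gamma_0$ unless we say otherwise. We always take $\delta$ small, and $o(1)$ tends to zero with $\delta$, uniformly in $t$ and $\tau$. We put
\[
\Lambda=|\log\delta|^3,\qquad t_1=\Lambda/\delta,\qquad t_2=\Lambda^2/\delta .
\]
We fix a smooth radial function $0\le\chi_0\le1$ on $\C$, supported in $B_1$ and equal to $1$ on $B_{1/2}$.

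A \emph{slice} is a plane on which $t$ and $s$ are constant. We write $\|\cdot\|$ and $\ip{\cdot,\cdot}$ for the norm and real inner product of $L^2$ on a slice. Sobolev norms use covariant derivatives. Indices $j,k$ run over $1,2$, and from now on $\alpha$ runs over $0,3$. The restriction of a solution to a slice is $u=(\Phi,A_1,A_2)$, and $\ff(u)=(D_1\Phi,D_2\Phi,F_{12},w)$. For a vector field $X$ on the slice we set
\begin{gather*}
u_\alpha=(D_\alpha\Phi,F_{\alpha1},F_{\alpha2}),\qquad K_X(u)=(X^jD_j\Phi,X^jF_{j1},X^jF_{j2}),\\
\B(u)=(D_1\Phi+iD_2\Phi,\ F_{12}-w).
\end{gather*}
Bogomolny's identity reads $\frac12|\ff(u)|^2=\omega_{12}+\frac12|\B(u)|^2$. By finite speed of propagation, $\ff$ has compact support on each slice, locally uniformly in $(t,s)$. Hence $\int\omega_{12}\,dx$ is continuous with values in $\pi\mathbb Z$, and so it always equals $2\pi$.

\subsection{Outline of the paper, and main ideas}

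Section \ref{sec:2d} treats the planar model and proves Theorem \ref{thm:curv}. In Section \ref{sec:wm} we solve the collision problem for wave maps into $M^0$. One null derivative of a wave map is parallel along the other family of null lines, so its direction is a holonomy. Positive curvature traps these directions in half-planes, and this forces the map to cross the tip of $M^0$ exactly once.

The solution of \eqref{AHM} is then followed in three regions. Outside the light cone of the collision (Section \ref{sec:ext}) we patch together the conserved excess currents of the two incoming strings. Energy estimates relative to the Bogomolny bound were introduced for this model in \cite{CJ}. For $-t_1\le t\le t_2$ (Section \ref{sec:coll}) we compare the solution with the wave map by a relative energy, in the spirit of Struwe's uniqueness argument \cite{Str}. An exponential loss in slow time would be fatal here. We lose only a power, because our test field acts as a translation near each string.

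After the collision (Section \ref{sec:after}) we patch together the currents of the outgoing strings. The obvious estimate is $\E'\le(1+o(1))\E/t$, which just fails to give $\E=o(t)$. The extreme case is a field whose tension across the gap equals its energy density, as for a string stretched across the gap. We show that a field with too little energy to span the gap stays a definite distance from that case. No dispersive estimates are used.

Section \ref{sec:proofs} completes the proofs, and three auxiliary lemmas are proved in an appendix.

\subsection{A lemma on conserved currents}\label{sec:currents}

For a vector field $X$ and a $1$-form $\Xi$ on $\R^{1+3}$, define
\[
\J[X,\Xi]^\mu=-T^{\mu\lambda}X_\lambda-V^\mu,\qquad\text{where }\ \iota_V(dt\wedge dx_1\wedge dx_2\wedge ds)=\Xi\wedge\omega .
\]
Then
\begin{equation}\label{div}
\dv\J[X,\Xi]=-T^{\mu\lambda}\pp_\mu X_\lambda-(d\Xi\wedge\omega)_{0123}.
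\end{equation}
Each of the four planes $x=\pm\zi$, $x=\pm\zo$ has the form $\Pi=\{x=z_0t+z_3s\}$, with $z_0\perp z_3$ and $1-|z_0|^2=\nu^2(1+|z_3|^2)$. We set
\[
X_\Pi=\pp_t+z_0\cdot\nabla_x,\quad \Xi_\Pi=\nu(ds+z_3\cdot dx),\quad \J_\Pi=\J[X_\Pi,\Xi_\Pi],\quad \rho_\Pi=\J_\Pi^0 .
\]

\begin{lemma}\label{lem:J}
The current $\J_\Pi$ is divergence-free and future causal. Moreover:
\begin{enumerate}
\item[(i)] Each component of $T$ and $\omega$ equals a constant multiple of $\omega_{12}$ up to $O(\sqrt{\rho_\Pi e})$. The constant is the one for the straight string on $\Pi$. In particular $e\le2\omega_{12}+C\rho_\Pi$, and $|\omega(Y,\cdot)|\lesssim|Y|\sqrt{\rho_\Pi e}$ for $Y\in\Pi$.
\item[(ii)] Up to $O(\delta^4e)$, the excess $\rho_\Pi$ is comparable to
\[
\textstyle\sum_\alpha|u_\alpha+K_{z_\alpha}(u)|^2+F_{03}^2+|\B(u)|^2 .
\]
Hence $\rho_{\Pi'}\lesssim\rho_\Pi+\delta^2e$ for any two of the planes. Also $|\B'(u)|^2\lesssim\rho_\Pi$, where $\B'$ is defined like $\B$, using the flat metric induced on slices by orthogonal projection onto $\Pi^\perp$.
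\item[(iii)] If $\Pi$ and $\Pi'$ meet along a kink with null direction $n$, normalized by $n^0=1$, then $\J_{\Pi'}=C_0\,\omega_{12}\,n+O(\sqrt{\rho_\Pi e})$ for a constant $C_0=O(\delta^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rest frame of $\Pi$ differs from ours by $O(\delta)$. In it, $(X_\Pi,\Xi_\Pi)$ is a positive multiple of $(\pp_t,ds)$. If $\mathbf E,\mathbf B$ are the electric and magnetic fields, the time component of $\J[\pp_t,ds]$ is
\[
\tfrac12\big(|D_0\Phi|^2+|D_3\Phi|^2+|(D_1+iD_2)\Phi|^2+|\mathbf E|^2+|\mathbf B-w\mathbf e_3|^2\big).
\]
The length of its spatial part is at most
\[
|D_0\Phi|\big(|D_3\Phi|^2+|(D_1+iD_2)\Phi|^2\big)^{1/2}+|\mathbf E|\,|\mathbf B-w\mathbf e_3| .
\]
So $\J_\Pi$ is causal, and $\rho_\Pi$ is comparable to the sum of the squares of $D_Y\Phi$ and $F(Y,\cdot)$, for $Y$ in an orthonormal basis of $\Pi$, and of the Bogomolny expressions in $\Pi^\perp$. This gives (ii), since the induced metric is Euclidean up to $O(\delta^2)$.

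On the kernel of the quadratic form $\rho_\Pi$ we have, in the rest frame, $T=e\,(dt^2-ds^2)$ and $\omega=e\,dx_1\wedge dx_2$. A quadratic form in $\ff$ that vanishes on this kernel is $O(\sqrt{\rho_\Pi e})$, which gives (i). On the kernel, $\J[X,\Xi]$ lies in $\Pi$ and has components $e(X^0-\Xi_3,X^3+\Xi_0)$. It is therefore parallel to $n=\pp_t\pm\pp_s$ when $\mathbf m(X,n)\pm\Xi(n)=0$. This condition is Lorentz invariant, and it holds for $(X_{\Pi'},\Xi_{\Pi'})$, as one sees in the rest frame of $\Pi'$. The bound on $C_0$ follows from (ii).
\end{proof}

Let $m(t,s)=\int\min_\Pi\rho_\Pi\,dx$. We call a slice \emph{good} if $m$ is below a small fixed constant, and \emph{bad} otherwise. By the lemma,
\begin{equation}\label{slice}
\int e\,dx\le4\pi+Cm,\qquad \|\B(u)\|^2\lesssim m+\delta^4 .
\end{equation}
Because $\omega$ is closed, for any $\phi(t,x,s)$ and any $Y=\pp_\alpha+z_\alpha\cdot\nabla_x$ with constant $z_\alpha$,
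\begin{equation}\label{transport}
\Big|\pp_\alpha\int\phi\,\omega_{12}\,dx-\int(Y\phi)\,\omega_{12}\,dx\Big|\lesssim\int|\nabla_x\phi|\,|\omega(Y,\cdot)|\,dx .
\end{equation}
We use this with $Y=\pp_s$ to cross the bad slices, on which $\int e\lesssim m$. If an interval $I$ contains a good slice, we obtain
\begin{equation}\label{goodbad}
\sup_{s\in I}W\le\sup_{s\in I\text{ good}}W+C\int_Im\,ds .
\end{equation}

\section{The planar model}\label{sec:2d}

\subsection{The moduli space}

A \emph{vortex} is a finite-energy solution $\uu$ of $\B(\uu)=0$. By Taubes' theorem \cite{JT}, the gauge classes with $\int\omega_{12}=\pi N$ correspond to unordered $N$-tuples of centers, which are the zeros of $\Phi$. They form the manifold $M_N$, with the elementary symmetric functions of the centers as smooth coordinates. Every vortex has $|\Phi|\le1$, and
\begin{equation}\label{decay}
|\ff(\uu)|\le C_Ne^{-c_N\dist(x,\{\text{centers}\})}
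\end{equation}
uniformly in the centers; see also \cite[Proposition 2.3]{LO}.

In this section we write $\bar D,D=D_1\pm iD_2$ and $\bar\pp,\pp=\pp_1\pm i\pp_2$. We identify a variation $(\varphi,a_1,a_2)$ of $u$ with $V=(\varphi,\beta)$, where $\beta=-i(a_1+ia_2)$. Put
\[
\DD V=(\bar D\varphi+\Phi\beta,\ \pp\beta+\bar\Phi\varphi),\qquad Q(V)=(\beta\varphi,\tfrac12|\varphi|^2).
\]
Then $\B(u+V)=\B(u)+d\B_uV+Q(V)$, where $d\B_uV$ is obtained from $\DD V$ by taking the real part of the second entry. The imaginary part vanishes exactly when $V$ is orthogonal to the gauge orbit. Let $\Psi=D\Phi$ and
\[
H_0=-\Delta+|\Phi|^2,\qquad H_1=-D_jD_j+F_{12}+|\Phi|^2 .
\]
Integration by parts gives
\begin{align}
\|\DD^*h\|^2&=\ip{h_1,H_1h_1}+\ip{h_2,H_0h_2}+2\ip{h_1,h_2\bar D\Phi},\label{W1}\\
\|\DD V\|^2&=\ip{\varphi,(H_1-2F_{12})\varphi}+\ip{\beta,H_0\beta}-2\ip{\varphi,\beta\Psi}.\label{W2}
\end{align}
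At a vortex, each $Y\in TM_N$ has a unique lift $n(Y)\in\ker\DD$, and the metric is $g(Y,Y)=\|n(Y)\|^2$. The Levi-Civita connection is the projection onto $\ker\DD$ of the gauge-covariant derivative of these lifts \cite[Section 2.2]{GJ}.

\begin{lemma}\label{lem:far}
Let $\uu$ have two centers $z_1,z_2$, at a large distance $R$. Then $g=\pi(|dz_1|^2+|dz_2|^2)+O(e^{-cR})$. If $X$ is a vector field with bounded derivatives that equals the constant $-\dot z_j$ on $B(z_j,R/8)$ for $j=1,2$, then
\[
\|n(\dot z_1,\dot z_2)-K_X(\uu)\|_{H^1}\lesssim e^{-cR}.
\]
Both estimates persist under differentiation in $z_1,z_2$.
\end{lemma}

\begin{proof}
The function $h=\log|\Phi|^2$ solves $\Delta h=e^h-1+4\pi\sum\delta_{z_j}$. Write $h=h_1+h_2+\varrho$, where $h_j$ belongs to a single vortex at $z_j$. Then
\[
-\Delta\varrho+e^{h_1+h_2}(e^\varrho-1)=-(1-e^{h_1})(1-e^{h_2}).
\]
The right side is $O(e^{-cR})$ in every $H^k$, and $-\Delta+e^{h_1+h_2}$ is uniformly invertible. By the implicit function theorem and uniqueness, $\varrho$ and its derivatives in the centers are $O(e^{-cR})$ in every $H^k$. Now use Samols' formula \cite{Sa}: off the centers, $n(\dot z)=(\Phi\eta,-\bar\pp\eta)$ with $\eta=\sum\dot z_j\,\pp h/\pp z_j$. For a single vortex this is $K_{-\dot z}$, with squared norm $\pi|\dot z|^2$.
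\end{proof}

The same decomposition shows that the vorticity near $z_j$ has mass $\pi$ and barycenter $z_j$, up to $O(e^{-cR})$. Together with \eqref{decay} this gives, for all two-vortex solutions,
\begin{equation}\label{vortW}
\Big|\int\phi\,\omega_{12}(\uu)-\pi\phi(z_1)-\pi\phi(z_2)\Big|\lesssim\Lip\phi .
\end{equation}

\subsection{Configurations close to a vortex}

In the next two lemmas $u$ is smooth, $\ff(u)$ has compact support, and $\int\omega_{12}=2\pi$. The first is a version of Halavati's stability theorem \cite{Ha}. We give a short proof in the norms we need.

\begin{lemma}\label{lem:newton}
If $\|\B(u)\|$ is small enough, there is a two-vortex solution $\uu=u+V$ with $\|V\|_{H^1}\lesssim\|\B(u)\|$. For any such $\uu$, with centers $z_1,z_2$,
\begin{gather}
\int_{\dist(x,\{z_1,z_2\})\ge r}|\ff(u)|^2\lesssim\|\B(u)\|^2+e^{-cr},\label{tail}\\
\Big|\int\phi\,\big(\omega_{12}(u)-\omega_{12}(\uu)\big)\Big|\lesssim\Lip\phi\ \|\B(u)\|\big(\|\B(u)\|+\|\ff(\uu)\|_{L^2(\operatorname{supp}\nabla\phi)}\big).\label{jac}
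\end{gather}
\end{lemma}

\begin{proof}
We use $\|\ff(u)\|\le C$ and $\|h\|_{L^4}^2\lesssim\|h\|\,\|h\|_{H^1}$. Since $1=|\Phi|^2+2w$, the operator $H_0$ is uniformly coercive. Also $F_{12}+|\Phi|^2\ge\frac12+(F_{12}-w)$. So \eqref{W1} gives $\|\DD^*h\|\ge c\|h\|_{H^1}$. Hence $\DD^{-1}:=\DD^*(\DD\DD^*)^{-1}$ is a right inverse, bounded from $H^{-1}$ to $L^2$. By \eqref{W2}, $\|V\|_{H^1}\lesssim\|\DD V\|+\|V\|$, so $\DD^{-1}$ is also bounded from $L^2$ to $H^1$. The equation $V=-\DD^{-1}(\B(u)+Q(V))$ is now solved by contraction in $H^1$, and it implies $\B(u+V)=0$.

Along the segment from $u$ to $\uu$, the fields $\ff$ change by $O(\|V\|_{H^1})$ in $L^2$. With \eqref{decay} this gives \eqref{tail}. The derivative of $\omega$ along the segment is the exterior derivative of $((i\varphi,D_j\Phi)+wa_j)\,dx_j$, which is bounded by $C|V||\ff|$. So the degree is preserved and \eqref{jac} holds.
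\end{proof}

Let $\cM$ be the set of two-vortex solutions in $u+L^2$, in all $H^1_{\rm loc}$ gauges. Its tangent space is the sum of $\ker\DD$ and the gauge directions $(i\chi\Phi,d\chi)$, $\chi\in H^1$. Let $P_T$ be the orthogonal projection onto it. The next lemma does not require $\|\B(u)\|$ to be small, and it is proved in the appendix.

\begin{lemma}\label{lem:tube}
On an $L^2$-neighborhood of $\cM$ of fixed radius, the nearest point $\uu=\pi_\cM(u)$ is a smooth gauge-equivariant function of $u$. With $\tilde u=u-\uu$,
\[
d\pi_\cM=P_T+O(\|\tilde u\|),\qquad \|\tilde u\|_{H^1}+\|\ff(u)-\ff(\uu)\|\lesssim\|\B(u)\| .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:curv}}

We first express the curvature through Green's operators, as is customary for gauge-theoretic moduli spaces. Let $G=H_0^{-1}$. Its kernel $G(x,x')$ is symmetric and positive. For a unit vector $V=(\varphi,\beta)\in\ker\DD$ put
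\[
I_0=\ip{|\varphi|^2,G|\varphi|^2},\qquad I_1=\ip{\beta\varphi,H_1^{-1}(\beta\varphi)}.
\]
Differentiating $\DD V'=0$ in the direction $V$ shows that the component of $\nabla_VV'$ orthogonal to $\ker\DD$ is
\[
S(V,V')=-\DD^{-1}(\beta\varphi'+\varphi\beta',\ \bar\varphi\varphi').
\]
Take $V'=iV$. Since $\DD\DD^*=H_1\oplus H_0$ at a vortex,
\[
\ip{S(V,V),S(V',V')}=I_0-4I_1=-\ip{S(V,V'),S(V',V)}.
\]
The curvature of $\nabla$ multiplies the first component by $-i\mathcal F$, where $S(V,V')-S(V',V)=-(i\mathcal F\Phi,d\mathcal F)$. Applying $\DD$ to this identity gives $\mathcal F=2G|\varphi|^2$, so the curvature of $\nabla$ contributes $2I_0$. By the Gauss equation, the sectional curvature of the plane spanned by $V$ and $iV$ is
\begin{equation}\label{K}
4I_0-8I_1 .
\end{equation}

It remains to determine the sign. For fixed $\varphi$, the right side of \eqref{W2} is minimized by $\beta=G(\varphi\bar\Psi)$. So this relation holds on $\ker\DD$. The translations are the complex multiples of $(\Psi,2w)$, and hence $2w=G|\Psi|^2$. The minimum is nonnegative, so for every $\psi\in H^1$,
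\begin{align*}
\ip{\psi,H_1\psi}&\ge\ip{|\psi|^2,G|\Psi|^2}+\ip{\psi\bar\Psi,G(\psi\bar\Psi)}\\
&=\tfrac12\iint G(x,x')\,|\psi(x)\Psi(x')+\Psi(x)\psi(x')|^2 .
\end{align*}
On the other hand,
\[
\ip{\psi,\beta\varphi}=\tfrac12\Re\iint G(x,x')\,\varphi(x)\varphi(x')\,\overline{\big(\psi(x)\Psi(x')+\Psi(x)\psi(x')\big)} .
\]
By Cauchy--Schwarz, $\ip{\psi,\beta\varphi}^2\le\frac12I_0\ip{\psi,H_1\psi}$. The choice $\psi=H_1^{-1}(\beta\varphi)$ gives $I_1\le I_0/2$, so \eqref{K} is nonnegative. Equality forces $\varphi\otimes\varphi$ to be a multiple of $\psi\otimes\Psi+\Psi\otimes\psi$. Then $\varphi\in\C\Psi$ and $V$ is a translation.

Finally, $M^0$ is the fixed set of the isometry induced by $x\mapsto-x$. So it is totally geodesic, its tangent planes are complex lines, and they contain no translations. \qed

\section{The collision problem for wave maps}\label{sec:wm}

The surface $M^0$ is $\C/\{\pm1\}$, with the smooth coordinate $Z=z^2$. Its metric has the form $2\pi\Gamma(|z|)^2|dz|^2$ \cite{Sa}. Let $k(r)=r\Gamma'(r)/\Gamma(r)$. In polar coordinates $(r,\vartheta)$ the curvature measure is $-k'(r)\,dr\,d\vartheta$. By Theorem \ref{thm:curv}, smoothness at the tip and Lemma \ref{lem:far}, the function $k$ decreases strictly from $1$ to $0$, and it decays exponentially with all derivatives. In particular, \emph{a sector of opening $\vartheta_0\le\pi$ in the $z$-plane has total curvature $\vartheta_0$.}

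We use slow variables $y=(y_0,y_3)$ and null coordinates $\xi=(y_0+y_3)/2$, $\eta=(y_0-y_3)/2$. A map $q$ is a wave map when $q_\xi$ is parallel along $\eta$-lines, or equivalently $q_\eta$ is parallel along $\xi$-lines. Away from the tip this reads
\begin{equation}\label{wm}
z_{\xi\eta}=-k(|z|)\,z_\xi z_\eta/z .
\end{equation}
Put $a=e^{i\gamma}$. With $y=(\delta t,\delta s)$ we have $\zi=a\xi-\bar a\eta$ and $\zo=a\xi+\bar a\eta+O(\delta^2|y|)$.

\begin{proposition}\label{prop:wm}
There is a smooth wave map $\hat q:\R^{1+1}\to M^0$ with bounded covariant derivatives of each positive order. Its centers $\pm\hat z$ are conjugated by $y_3\mapsto-y_3$. For $y_3\ge0$ and $|y|\ge C$ they satisfy
\begin{equation}\label{wmas}
\hat z=a\xi+\bar a|\eta|+O(1),\qquad |\hat z_\xi-a|+|\hat z_\eta-\bar a\operatorname{sgn}\eta|\lesssim e^{-c|\eta|}.
\end{equation}
For $\eta\le-C$ the term $O(1)$ is $O(e^{-c|\eta|})$.
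\end{proposition}

\begin{proof}
{\bf Step 1: construction.} For $C_0$ large, integrate \eqref{wm} from $\xi,\eta=-\infty$ on the set $\{\eta\le-C_0\}$. Since $|a\xi-\bar a\eta|\ge c|y|$, a contraction argument gives a solution equal to $a\xi-\bar a\eta+O(e^{-c|\eta|})$ in $C^1$, with $z_\xi=a+O(e^{-c|y|})$. The same construction works on $\{\xi\le-C_0\}$, and the two solutions agree on the overlap. They cover $\{y_0\le-2C_0\}$. Smooth wave maps from $\R^{1+1}$ into a complete manifold exist globally \cite{Gu}, so we obtain $\hat q$. By uniqueness, $Z(y_0,-y_3)=\overline{Z(y_0,y_3)}$.

Let $\Omega=\{-\pi/2<\arg z<\gamma\}$, and define on its closure
\[
\sX(z)=\Im(az),\qquad
\sY(z)=\begin{cases}\Im(a\bar z)&\text{if }|\arg z|\le\gamma,\\ (-\sin2\gamma\,\Im z^2)^{1/2}&\text{if }\arg z\le-\gamma.\end{cases}
\]
The function $\sY$ is homogeneous of degree one, positive and $C^1$ in $\Omega$, and zero on $\pp\Omega$. We claim that at every point with $y_3>0$,
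\begin{equation}\label{inv}
\text{one center $z$ lies in $\Omega$, and }\ \pp_\eta\sX(z)>0 .
\end{equation}
The inequality says that $-\gamma<\arg z_\eta<\pi-\gamma$.

The claim holds for $\eta\le-C_0$. Indeed, there $\Im(z_\xi\bar z)>0$ and $\Im(a\bar z)>0$. So along a $\xi$-line, $\vartheta=\arg z$ increases from $\gamma-\pi$, passes $-\pi/2$ at $y_3=0$, and stays below $\gamma$. By \eqref{wm}, $\arg z_\eta=\pi-\gamma-\int k\,d\vartheta$, which lies in the required range.

Suppose now that \eqref{inv} holds for $y_0<y_*$. Then $z$ extends continuously to $\{y_0\le y_*,\ y_3\ge0\}$. Fix a point of this set, and let $p\in\overline\Omega$ be its image. We will use the Gauss--Bonnet theorem: parallel transport around a simple loop rotates vectors by the enclosed curvature, in the sense in which the loop is traversed. Unbounded loops are closed by an arc of a large circle, and we pass to the limit. Transport along radial lines preserves arguments.

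{\bf Step 2: the direction of $q_\xi$.} The image of the past $\eta$-line comes from infinity in the direction $\arg z=-\gamma$, with $z_\xi\to a$. It stays in $\Omega$ until it reaches $p$, and $\sX$ increases strictly along it from the value $\xi\sin2\gamma$.

If $p\ne0$ and $\sX(p)\ge0$, continue this curve by the outward radial ray. The resulting loop is simple, clockwise, and contained in $\overline\Omega\cap\{\sX\ge\xi\sin2\gamma\}$. Hence
\begin{equation}\label{h1}
\arg z_\xi=\gamma-\Theta,\qquad0<\Theta<\tfrac\pi2+\gamma .
\end{equation}
Otherwise, continue it by the inward radial segment to the tip, followed by the ray $\arg z=-\gamma$. This loop is again simple and clockwise. It encloses a proper part of the sector $-\pi/2<\arg z<-\gamma$. In the coordinate $Z$ the initial vector has argument zero, so
\begin{equation}\label{h2}
\arg Z_\xi=-\Theta,\qquad0<\Theta<\tfrac\pi2-\gamma .
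\end{equation}
In both cases $\pp_\xi\sY(z)>0$ when $p\in\Omega$. Following a $\xi$-line from the axis $y_3=0$, we conclude that $\sY(z)>0$, and hence $z\in\Omega$, also at $y_0=y_*$, $y_3>0$.

{\bf Step 3: the direction of $q_\eta$.} Let $p\in\Omega$. The past $\xi$-line crosses the axis at a point whose image $p_0$ lies in $-i[0,\infty)$ or in $(0,\infty)$. Before the crossing, its image is the mirror image of the $\eta$-curve ending at $p_0$. After the crossing, $\sY$ increases strictly, and it continues to do so along the outward radial ray from $p$. We add this ray to form a loop.

If $p_0\in-i[0,\infty)$, represent the mirror image by $z\mapsto-\bar z$. It then lies in the sector $\gamma-\pi<\arg z<-\pi/2$ and starts with $z_\eta=-\bar a$. The loop is simple and clockwise. It encloses a proper part of the half-plane $\gamma-\pi<\arg z<\gamma$. So $\arg z_\eta=\pi-\gamma-\Theta$ with $0<\Theta<\pi$.

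If $p_0>0$, represent the mirror image by $z\mapsto\bar z$. It then lies in the sector $-\gamma<\arg z<\pi/2$, comes from the direction $\arg z=\gamma$, and starts with $z_\eta=\bar a$. The function $\Im(a\bar z)$ increases strictly along it, so $\sY<\sY(p_0)$ wherever it meets $\Omega$ before $p_0$. Thus the loop is simple. It is counterclockwise and encloses a proper part of the right half-plane. So
\begin{equation}\label{h3}
\arg z_\eta=-\gamma+\Theta,\qquad0<\Theta<\pi .
\end{equation}
In both cases $\pp_\eta\sX(z)>0$.

{\bf Step 4: continuation.} We have shown that \eqref{inv} holds near each point of $\{y_0=y_*,\ y_3\ge0\}$, except possibly an axis point with $Z\le0$. At such a point \eqref{h2} applies, and $Z_\eta=\overline{Z_\xi}$ by symmetry. So $\pp_{y_3}\Im Z<0$. At nearby points with $y_3>0$ we therefore have $-\pi/2<\arg z<0$ and
\[
\arg z_\eta=\arg Z_\eta-\arg z\in(0,\pi-\gamma).
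\]
Thus \eqref{inv} holds there too. Only the compact part $\eta\ge-C_0$ of the half-line is in question, so \eqref{inv} extends past $y_*$. This proves the claim.

{\bf Step 5: asymptotics.} We now know that $\sX(z)\ge\xi\sin2\gamma$ for $y_3\ge0$. For $\xi\ge1$ the loop in \eqref{h1} encloses only points with $|z|\ge c\xi$, so $\Theta\lesssim e^{-c\xi}$. For $\eta\ge1$ we have $\sX(p_0)>0$, so \eqref{h3} applies. That loop lies in the right half-plane and outside a disc of radius $c\eta$, so $\Theta\lesssim e^{-c\eta}$. Parallel transport preserves lengths, and $\Gamma\to1$ exponentially. This gives the derivative estimates in \eqref{wmas}, and integration in $\eta$ gives the rest. Outside a compact set, the coefficient in \eqref{wm} is $O(e^{-c|y|})$. Differentiating the equation and integrating along null lines bounds the higher derivatives. All bounds are locally uniform in $\gamma$.
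\end{proof}

\section{Estimates outside the light cone}\label{sec:ext}

In this section $\ell=|\zi|$, and $\Pi_\pm$ are the incoming planes. Define
\[
M_\pm(t,s)=\int(x\mp\zi)\,\chi_0\big(4(x\mp\zi)/\ell\big)\,\omega_{12}\,dx .
\]

\begin{proposition}\label{prop:ext}
Let $t_0\ge-\tau$, and suppose that $L:=|s_0|-t_0$ satisfies $\delta L\ge\max\{1,\log^2(|t_0|+L)\}$. Then at time $t_0$, on $I=[s_0-1,s_0+1]$, we have $W\le C$ and $|M_\pm|\le e^{-c\delta L}$. Moreover, for every $r>0$,
\[
\int_I\!\int\rho^*\le e^{-c\delta L},\qquad \int_I\!\int_{\dist(x,\pm\zi)\ge r}e\lesssim e^{-c\delta L}+e^{-cr}.
\]
\end{proposition}

\begin{proof}
We work on the intervals $I_t=\{|s-s_0|\le1+t_0-t\}$, for $-\tau\le t\le t_0$. There $\pm z^*=\pm\zi$ as unordered pairs, and $\ell\ge c\delta(|t|+L)$. As a bootstrap hypothesis, assume that $W$ is at most a small fixed multiple of $\ell$.

Let $\chi=\chi_0((x-\zi)/\ell)$ and
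\[
\J=\chi\J_{\Pi_+}+(1-\chi)\J_{\Pi_-},\qquad E(t)=\int_{I_t}\!\int\J^0 .
\]
This current is causal. We have $|d\chi|\lesssim1/\ell$ and $|\J_{\Pi_+}-\J_{\Pi_-}|\lesssim\delta e$. So $\dv\J$ is supported in the gap $\{\dist(x,\pm\zi)\ge\ell/8\}$, and it is $O(e/(|t|+L))$.

The two planes induce the same metric on slices, so $\|\B'(u)\|^2\lesssim\int\J^0dx$. On good slices we apply Lemma \ref{lem:newton} in linear coordinates that make this metric Euclidean. By the bootstrap hypothesis, \eqref{vortW} and \eqref{jac}, the centers lie within $\ell/16$ of $\pm\zi$. Since $e\lesssim\J^0+|\ff(u)|^2$, estimate \eqref{tail} gives
\begin{equation}\label{gap}
\int_{\rm gap}e\,dx\lesssim\int\J^0dx+e^{-c\ell}.
\end{equation}
On bad slices the same bound follows from \eqref{slice}. Hence
\[
E'\le\frac{CE}{|t|+L}+C|I_t|\,e^{-c\delta(|t|+L)},\qquad E(-\tau)\lesssim|I_{-\tau}|\,e^{-c\delta(\tau+L)} .
\]
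Gronwall's inequality loses only polynomial factors, and the hypothesis on $L$ lets the exponentials absorb them. Therefore
\[
E(t)\le e^{-c\delta(L+\max(-t,0))}.
\]

By \eqref{transport} and Lemma \ref{lem:J}(i),
\[
|\pp_tM_\pm|+|\pp_sM_\pm|\lesssim\int\sqrt{\J^0e}\,dx+\int_{\rm gap}e\,dx .
\]
We average $M_\pm$ over a unit interval in $s$, integrate in time from $-\tau$, and then bound the oscillation on that interval. This gives $|M_\pm|\le e^{-c\delta L}$. On a good slice, $M_\pm/\pi$ is the displacement of the corresponding center from $\pm\zi$, up to $O(\|\B'(u)\|+e^{-c\ell})$. So $W\le C$ on good slices, and on all slices by \eqref{goodbad}. This closes the bootstrap. The remaining claims follow from \eqref{gap} and \eqref{tail}.
\end{proof}

The kinks lag behind the planes $|s|=t$ by a distance of order $\delta^2t$, so we also need an estimate adapted to the true light cone. For $t\ge t_2$ put
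\begin{equation}\label{Lr}
L=L(t)=\delta^{-1}(\delta t)^{3/4},\qquad r=c_1\delta L,\qquad \chi_\pm=\chi_0((x\mp\zi)/r),
\end{equation}
with $c_1$ small and fixed. Note that $\delta L/\log^2t\to\infty$ as $\delta\to0$, uniformly in $t\ge t_2$.

\begin{proposition}\label{prop:cone}
For $t\ge t_2$ and $I=\{\nu t+L\le|s|\le4t\}$,
\[
\int_I\!\int_{|x\mp\zi|\le r}\rho^*+\int_I\!\int_{r/2\le|x\mp\zi|\le r}e\le t^{-50}.
\]
For $s\in I$ the two integrals $\int\chi_\pm\omega_{12}\,dx$ equal $\pi+o(1)$, and their sum is $2\pi+O(t^{-40})$.
\end{proposition}

\begin{proof}
Denote the given time by $t_0$, and freeze $L$ and $r$ at their values at $t_0$. If $t_0\le\delta^{-6}$, then $(1-\nu)t_0\le L/2$, and Proposition \ref{prop:ext} gives the first claim.

If $t_0>\delta^{-6}$, then $r\ge ct_0^{5/8}$. Consider the domain
\[
t+L/2\le|(x,s)|\le10t_0-t,\qquad \max(-\tau,-L/8)\le t\le t_0 .
\]
In it the tubes $|x\mp\zi|\le r$ are disjoint, and at time $t_0$ it contains the sets in the statement. Let $\psi_\pm=\chi_0(4(x\mp\zi)/r)$ and
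\[
\J=\J\big[\pp_t+(\chi_+-\chi_-)v\pp_2,\ \psi_+\Xi_{\Pi_+}+\psi_-\Xi_{\Pi_-}\big].
\]
This current is causal, by Lemma \ref{lem:J} and the dominant energy condition. Its time component is comparable to $\rho^*+(1-\psi_+-\psi_-)e$. The first term of \eqref{div} is $O(e/r)$ and is supported where $\psi_\pm=0$. Both $d\psi_\pm$ and $\Xi_{\Pi_\pm}$ annihilate $X_{\Pi_\pm}$, so the second term is bounded by
\[
C|d\psi_\pm|\,|\omega(X_{\Pi_\pm},\cdot)|\lesssim r^{-1}\sqrt{(1-\psi_\pm)\rho^*e}.
\]
Hence $|\dv\J|\lesssim\J^0/r$.

On the initial face, $\int\J^0\le t_0^Ce^{-cr}$ by Proposition \ref{prop:ext}. (If that face is $t=-\tau>-L/8$, its part with $|s|<L/4$ lies in the vacuum region.) The Gronwall factor is $e^{Ct_0/r}\le e^{Ct_0^{3/8}}$, and the first claim follows.

The second claim holds for some $|s|$ near $3t$, on each side, by Proposition \ref{prop:ext}. It extends to $I$ by \eqref{transport} and the first claim.
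\end{proof}

\section{The collision}\label{sec:coll}

\begin{proposition}\label{prop:coll}
For $-t_1\le t\le t_2$ and all $s$ we have $W\le C$. At $t=t_2$,
\[
\int_{|s|\le4t}\Big(\int\rho^*dx+\int_{\dist(x,\pm z^*)\ge\Lambda}e\,dx\Big)ds\lesssim\delta .
\]
\end{proposition}

\begin{proof}
In this proof $\pp_0,\pp_3$ are derivatives in $y=(\delta t,\delta s)$, and $u_\alpha$ and $f:=F_{03}$ are components in these variables. By Proposition \ref{prop:ext} it suffices to work in the trapezoid
\[
-\Lambda\le y_0\le\Lambda^2,\qquad|y_3|\le6\Lambda^2-2y_0 .
\]

{\bf Step 1: the relative energy.} Let $\nabla_\alpha$ act as $D_\alpha$ on charged components and as $\pp_\alpha$ on the others. Equations \eqref{AHM} give
\begin{gather}
\nabla_0u_0-\nabla_3u_3=-\delta^{-2}d\B_u^*\B,\label{E1}\\
\DD_uu_0=\nabla_0\B+(0,i\delta^2\pp_3f),\qquad\DD_uu_3=\nabla_3\B+(0,i\delta^2\pp_0f),\label{E2}\\
\pp_0\se=\pp_3\ip{u_0,u_3},\qquad\se:=\tfrac12\big(\|u_0\|^2+\|u_3\|^2+\delta^2\|f\|^2+\delta^{-2}\|\B\|^2\big).\label{E3}
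\end{gather}
Locally in $y$ there is a gauge in which $u$ is independent of $y$ for large $|x|$, so that $y\mapsto u$ is smooth into an affine $L^2$ space. Write $u=\uu+\tilde u$ as in Lemma \ref{lem:tube}, and let $q(y)\in M_2$ be the class of $\uu$. We assume as a bootstrap hypothesis that
\begin{equation}\label{boot2}
\|\tilde u\|\le\delta^{1/3},\qquad\dist(q,\hat q)\le\delta^{1/10}.
\end{equation}
For $q$ near $\hat q(y)$, let $Y_\alpha(y,q)$ be the parallel transport of $\pp_\alpha\hat q(y)$ to $q$ along the short geodesic. Define $\re$ and $\mathfrak p$ like $\se$ and $\ip{u_0,u_3}$, with $u_\alpha$ replaced by $u_\alpha-n(Y_\alpha)$. Then $|\mathfrak p|\le\re$ and $\se\lesssim1+\re$. By Lemmas \ref{lem:J}(ii), \ref{lem:far} and \ref{lem:tube}, for $|y|\ge\Lambda$,
\begin{equation}\label{compare}
\re\ \text{ and }\ \delta^{-2}\!\int\rho^*dx\ \text{ are comparable up to }\ O\big(\delta^2(1+\se)+|\pp\hat z-\pp z^*|^2\big),
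\end{equation}
where the signs of $\hat z$ and $z^*$ are matched.

At $y_0=-\Lambda$ we use Proposition \ref{prop:ext}. Every unit interval in $s$ contains a slice with $\|\B\|\lesssim\delta^2$. That slice is within $C\delta^2$ of a vortex whose centers are within $C\delta^2$ of $\pm\zi$. The other slices in the interval are within $C\delta$ of it in $L^2$, modulo gauge. So \eqref{boot2} holds initially with room to spare, and $\int\re\,dy_3\lesssim\delta$ by \eqref{compare}.

Call a quantity \emph{negligible} if it is $O(\delta^{1/3}(1+\se))$. Write $\simeq$ for equality up to negligible terms and their first derivatives in $y$. Let $P$ be the projection onto $\ker\DD_\uu$, and put $N_\alpha=(1-P)u_\alpha$ and $q_\alpha=\pp_\alpha q$. By Lemma \ref{lem:tube},
\[
Pu_\alpha=n(q_\alpha)+O(\delta^{1/3}\|u_\alpha\|),\qquad\|\tilde u\|_{H^1}+\|\ff(u)-\ff(\uu)\|\lesssim\|\B\|\lesssim\delta\sqrt{\re}.
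\]
In particular $|q_\alpha-Y_\alpha|^2+\|N_\alpha\|^2\lesssim\re$ up to a negligible term.

{\bf Step 2: the test field.} Let $\lambda=(1+|y|)^{-1}$. By \eqref{wmas} this is comparable to $(1+|\hat z|)^{-1}$. For large $|\hat z|$ define a vector field on the slice by
\[
X=-\big[\chi_0((x-\hat z)/|\hat z|)-\chi_0((x+\hat z)/|\hat z|)\big]\,\pp_0\hat z ,
\]
and cut it off in $y$ so that it vanishes where $|\hat z|\le C$. Set
\[
\cR(y,\uu)=n(Y_0)-K_X(\uu),\qquad\cY=K_X(u)+\cR .
\]
We have $|\nabla_xX|\lesssim\lambda$ and $\|\cR\|_{H^1}\lesssim\lambda$. The differential of $\cR$ along $\cM$, as a map into $L^2$, is also $O(\lambda)$. For large $|y|$ these bounds follow from Lemma \ref{lem:far}, and for bounded $|y|$ from compactness. In a gauge direction the differential multiplies $\cR$ by $i\chi$ with $\chi\in H^1$, so it obeys the same bound.

We claim that
\begin{equation}\label{mom}
\pp_0\,g(q_0,Y_0)-\pp_3\,g(q_3,Y_0)\simeq g(q_0,\nabla_0Y_0)-g(q_3,\nabla_3Y_0)+O(\lambda\re),
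\end{equation}
where $\nabla_\alpha Y_0$ is the total covariant derivative along $q(y)$. To prove it, we test $\pp^\mu T_{\mu j}=0$ against $X^j$ and \eqref{E1} against $\cR$. This gives
\begin{multline}\label{mom0}
\pp_0\ip{u_0,\cY}-\pp_3\ip{u_3,\cY}\simeq\sum_\alpha\pm\Big[\ip{u_\alpha,K_{\pp_\alpha X}(u)+\pp_\alpha\cR}+\mathfrak q(u_\alpha,u_\alpha)\Big]\\
-\delta^{-2}\ip{\B,d\B_u\cY}+O(\lambda\delta^2\|f\|^2).
\end{multline}
The sign is $+$ for $\alpha=0$ and $-$ for $\alpha=3$. The derivative $\pp_\alpha\cR$ is taken at fixed $\uu$. For $V=(\varphi,a_1,a_2)$ and $V'=(\varphi',a_1',a_2')$,
\[
\mathfrak q(V,V')=\int\Big(\pp_kX^ja_ja'_k-\tfrac12(\dv X)\,V\cdot V'\Big)dx+\ip{V,d\cR(P_TV')} .
\]
This bilinear form has norm $O(\lambda)$. Replacing $K(u)$ by $K(\uu)$ causes negligible errors. So the left side of \eqref{mom0} matches that of \eqref{mom}, and the first term in the bracket is $g(q_\alpha,\pp_\alpha Y_0)$, with the derivative taken at fixed $q$.

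{\bf Step 3: the remaining terms.} A direct computation gives
\[
d\B_uK_X(u)=X^j\nabla_j\B+\big((\pp_1+i\pp_2)X^j\,D_j\Phi,\ F_{12}\dv X\big).
\]
We use this at $u$ and at $\uu$, together with $d\B_\uu n(Y_0)=0$. The result is
\[
d\B_u\cY=X^j\nabla_j\B+O\big(|\nabla_xX|\,|\ff(u)-\ff(\uu)|+|\tilde u|\,|\cR|\big).
\]
After an integration by parts in the first term, $\delta^{-2}|\ip{\B,d\B_u\cY}|\lesssim\lambda\delta^{-2}\|\B\|^2\lesssim\lambda\re$.

If $V$ is gauge-orthogonal, an integration by parts shows that the integral in $\mathfrak q(V,V)$ equals $\ip{V,dK_X(V)}$. Since $K_X+\cR=n(Y_0)$ on $\cM$, we get $\mathfrak q(n(q_\alpha),n(q_\alpha))=g(q_\alpha,\nabla_{q_\alpha}Y_0)$. In the cross terms we replace $q_\alpha$ by $Y_\alpha$, and obtain
\[
\mathfrak q(u_\alpha,u_\alpha)\simeq g(q_\alpha,\nabla_{q_\alpha}Y_0)+\ip{N_\alpha,Z_\alpha}+O(\lambda\re),
\]
where $Z_\alpha(y,\uu)\in L^2$ represents $\mathfrak q(\cdot,n(Y_\alpha))+\mathfrak q(n(Y_\alpha),\cdot)$.

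It remains to remove the term linear in $N_\alpha$. Let $h=(\DD_\uu\DD_\uu^*)^{-1}\DD_\uu Z_\alpha$, so that $(1-P)Z_\alpha=\DD_\uu^*h$. The field $h$ is gauge-equivariant, and it is bounded in $H^1$ together with its derivatives in $y$ and $q$. So its total derivatives in $y$ are $O(1+\sqrt\se)$ in $L^2$. Now
\[
\ip{N_\alpha,Z_\alpha}=\ip{\DD_uu_\alpha,h}+O\big(\|u_\alpha\|\,\|\tilde u\|_{L^4}\|h\|_{L^4}\big).
\]
Insert \eqref{E2} and move the $y$-derivatives onto $h$. Since $\|\B\|+\delta^2\|f\|\lesssim\delta\sqrt\se$, we find $\ip{N_\alpha,Z_\alpha}\simeq0$. This proves \eqref{mom}.

{\bf Step 4: Gronwall's inequality.} Combining \eqref{E3}, \eqref{mom} and $\nabla_0q_3=\nabla_3q_0$ gives
\[
\pp_0\re-\pp_3\mathfrak p\simeq-g(q_0-Y_0,\nabla_0Y_0-\nabla_3Y_3)-g(q_3-Y_3,\nabla_0Y_3-\nabla_3Y_0)+O(\lambda\re).
\]
The map $\hat q$ is a wave map into $M_2$, and the curvature near $\hat q(y)$ is $O(\lambda^2)$. So both combinations of derivatives of $Y$ are bounded by $C\lambda^2\dist(q,\hat q)(1+|q_0|+|q_3|)$. The right side is therefore $O(\lambda\re+\lambda^3\dist(q,\hat q)^2)$, up to negligible terms. By the first variation of length,
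\[
|\pp_\alpha\dist(q,\hat q)|\le|q_\alpha-Y_\alpha| .
\]
Let $E(y_0)=\int\big(\re+(1+y_0^2)^{-1}\dist(q,\hat q)^2\big)dy_3$, and integrate over the trapezoid. Its sides move inward with speed $2$, so the flux through them controls $\re$ and absorbs the negligible boundary terms. We obtain
\[
E(y_0)\lesssim\delta^{1/3}\Lambda^4+\int_{-\Lambda}^{y_0}\frac{E(y')}{1+|y'|}\,dy',\qquad\text{and hence}\qquad E\le\Lambda^C\delta^{1/3}\le\delta^{1/4}.
\]
The Sobolev inequality in $y_3$ now gives $\dist(q,\hat q)^2\lesssim\Lambda^4\delta^{1/4}$ and
\[
\|\tilde u\|^2\lesssim\int\|\tilde u\|\big(\|\tilde u\|+\|u_3\|\big)\,dy_3\lesssim\delta\Lambda^2 .
\]
This closes the bootstrap \eqref{boot2}.

By \eqref{wmas}, the centers of $\uu$ are within $C$ of $\pm z^*$. So $W\le C$ on good slices, by \eqref{vortW} and \eqref{jac}. Since $\int m\,ds\lesssim\delta\Lambda^2$, the same holds on all slices by \eqref{goodbad}. The estimate at $t_2$ follows from \eqref{compare}, \eqref{wmas}, \eqref{decay} and Lemma \ref{lem:tube}.
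\end{proof}

\section{After the collision}\label{sec:after}

\begin{proposition}\label{prop:after}
There is $\kappa>0$ such that, for all $t\ge t_2$,
\[
\sup_{|s|\le4t}W\lesssim(\delta t)^{1-\kappa/2},\qquad\int_{|s|\le4t}\int\rho^*\lesssim\delta(\delta t)^{1-\kappa}.
\]
\end{proposition}

The proof uses two lemmas from the appendix. The second one concerns the quantity
\[
e^\sharp:=e+T_{11}=|D_0\Phi|^2+|D_1\Phi|^2+F_{02}^2+F_{03}^2+F_{12}^2+F_{13}^2 .
\]

\begin{lemma}\label{lem:CZ}
For every $\ep>0$ there is $C_\ep$ with the following property. Let $Q$ be a square in the $(t,x_1)$-plane, and $2Q$ its concentric double. Suppose that smooth functions on $2Q$, with $\bar e,\bar p$ real, satisfy $|\bar p|\le\bar e$ and $(\pp_t+i\pp_1)(\bar e+i\bar p)=\pp_1h$. If $S\subset Q$ and $|S|\le|Q|/C_\ep$, then
\[
\int_S\bar e\le\ep\int_{2Q}\bar e+C_\ep\int_{2Q}|h| .
\]
\end{lemma}

\begin{lemma}\label{lem:equi}
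For every $\ep>0$ there are $R$ and $C_\ep$ with the following property. If a smooth solution of \eqref{AHM} on a Euclidean ball $B_R\subset\R^4$ has $\int_{B_R}e\le1/C_\ep$, then
\[
\int_{B_1}e\le\ep R^{-4}\int_{B_R}e+C_\ep\int_{B_R}e^\sharp .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:after}]
The small number $\kappa$ will be fixed in Step 3, and $\delta$ is small depending on $\kappa$. We keep the notation \eqref{Lr}, and we now put $\ell=\theta\nu t$.

{\bf Step 1: the functional.} Choose an odd function $\sigma$ with $\sigma=1$ on $[1-4\kappa,\infty)$, $0\le\sigma'\le1+5\kappa$ and $|\sigma''|\lesssim1/\kappa$. It is always evaluated at $x_1/\ell$. Choose $b\in C_c^\infty(\R)$ equal to the identity on $[-4,4]$. Set
\[
\J=\J\Big[\pp_t+\theta\nu\sigma\,\pp_1,\ \ d\big(\nu s+v\sigma\,\delta t\,b(x_2/\delta t)\big)\Big],\qquad
\psi=1-\sum_\pm\chi_0\Big(\frac{x\mp\zo}{3\kappa\ell}\Big).
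\]
Consider $|s|\le t+2L$. Where $\psi<1$, the current $\J$ is that of the corresponding outgoing plane, so $\J^0\ge0$. Everywhere $\J^0=e-\omega_{12}+O(\delta e)$. Also $|z^*-\zo|+r=o(\ell)$.

Let $\zeta_0$ be a cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $\chi=\chi_++\chi_-$, define
\[
\zeta=(1-\chi)\,\zeta_0\Big(\frac{|s|-t}L\Big)+\chi\,\zeta_0\Big(\frac{|s|-\nu t}L\Big).
\]
This cutoff removes the incoming strings beyond the kinks. Put
\[
\E(t)=\int_{\R^3}\zeta\J^0+\delta^2L,\qquad H(t)=\int_{\R^3}\zeta\big((1-\psi)\J^0+\psi e\big)+\delta^2L .
\]
By Proposition \ref{prop:coll} and Lemma \ref{lem:J}(ii), $H(t_2)\lesssim\delta^2L(t_2)$. We assume as a bootstrap hypothesis that
\begin{equation}\label{boot3}
H\le\delta^2t,\qquad\sup_{|s|\le4t}W\le(\delta t)^{1-\kappa/4}.
\end{equation}
Propositions \ref{prop:ext} and \ref{prop:cone} control the set where $\zeta<1$, so
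\begin{equation}\label{mH}
\int_{|s|\le4t}m\,ds\lesssim H .
\end{equation}

We claim that $\E=(1+o(1))H$. On the support of $\psi$, the cutoff $\zeta$ does not depend on $x$. So it suffices to estimate $\int\psi\,\omega_{12}\,dx$ slice by slice. On every slice this integral is $O(W/\kappa\ell)=o(1)$, and the bad slices have measure $O(H)$. On a good slice the centers are within $o(\ell)$ of $\pm\zo$, and \eqref{jac} improves the bound to $C(\kappa\ell)^{-1}\|\B\|^2+Ce^{-c\kappa\ell}$. By \eqref{slice}, \eqref{mH} and $H\ge\delta$, the total is $o(H)$.

{\bf Step 2: the derivative.} We show that $\int|\J^\mu\pp_\mu\zeta|\lesssim\delta^2L/t$. By Propositions \ref{prop:ext} and \ref{prop:cone}, the support of $d\zeta$ carries energy $O(t^{-50})$, apart from the sets
\[
|x\mp\zi|\le r/2,\qquad\nu t+L\le|s|\le\nu t+2L .
\]
On each of these, Lemma \ref{lem:J}(iii) gives $\J=C_0\omega_{12}n+O(\sqrt{\rho^*e})$, with $C_0=O(\delta^2)$. The function $|s|-\nu t$ is constant along $n$, so $|n\zeta|\lesssim1/t$. The energy of these sets is $O(L)$ and their excess is $O(t^{-50})$, which proves the bound.

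The $1$-form in $\J$ is closed, so \eqref{div} yields
\begin{equation}\label{Eprime}
\E'=\frac1t\int_{\R^3}\zeta\sigma'\,(e-e^\sharp)+O\Big(\frac{\delta H+\delta^2L}t\Big).
\end{equation}
In particular $|\E'|\le C\E/t$, with $C$ independent of $\kappa$.

{\bf Step 3: the gain.} Let $J=[t,(1+\kappa^2)t]$ be an interval on which \eqref{boot3} holds. On $J$, both $H$ and $\E$ equal $(1+O(\kappa^2))\E(t)$. Put
\[
\mathcal A=\frac1{|J|\E(t)}\int_J\int\zeta\sigma'e,\qquad\mathcal A^\sharp=\frac1{|J|\E(t)}\int_J\int\zeta\sigma'e^\sharp .
\]
Since $\psi=1$ for $|x_1|\le(1-3\kappa)\ell$, we have $\mathcal A\le1+6\kappa$.

In this strip, let $\bar e,\bar p,\bar e^\sharp$ be the integrals of $e,T_{01},e^\sharp$ over $(x_2,s)$, taken against a fixed cutoff that passes from $1$ to $0$ in $2t\le|s|\le3t$. By Proposition \ref{prop:ext}, exchanging this cutoff for $\zeta$ costs $O(t^{-50})$. Conservation of energy and momentum gives
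\[
\pp_t\bar e-\pp_1\bar p=0,\qquad\pp_t\bar p+\pp_1\bar e=\pp_1\bar e^\sharp,
\]
up to cutoff errors of the same size in $L^1(dx_1)$. We absorb these by integrating them in $x_1$. Thus Lemma \ref{lem:CZ} applies, with $h=i\bar e^\sharp+O(t^{-50})$, on every square $Q$ of side $\kappa^2\ell(t)$ whose double lies in the strip over $J$.

Fix $\ep>0$. Let $S\subset Q$ be the set of points whose disc of radius $2R$ carries more than half the energy allowed in Lemma \ref{lem:equi}, as measured by $\bar e$. By \eqref{boot3},
\[
|S|\le C_\ep\int_{2Q}\bar e\le C_\ep\,\kappa^2\ell\,\delta^2t=o(|Q|).
\]
We use Lemma \ref{lem:CZ} on $S$. On $Q\setminus S$ we integrate the inequality of Lemma \ref{lem:equi} over the centers of the balls. Together they give
\[
\int_Q\bar e\le C\ep\int_{2Q}\bar e+C_\ep\int_{2Q}\bar e^\sharp+t^{-40}.
\]
Multiply by $\sup_{2Q}\sigma'$ and sum over a grid of squares. The oscillation of $\sigma'$ on $2Q$ is $O(\kappa)$. The two ends of $J$ that the grid misses have length $o(|J|)$. Hence
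\[
\mathcal A\le C\ep+C_\ep(\mathcal A^\sharp+\kappa),
\]
with $C$ and $C_\ep\ge1$ independent of $\kappa$. Fix $\ep$ with $C\ep\le\frac14$, and then $\kappa\le1/(18C_\ep)$ small. We get $\mathcal A^\sharp\ge(\mathcal A-\frac12)/C_\ep$, and therefore
\[
\mathcal A-\mathcal A^\sharp\le1+6\kappa-\frac1{2C_\ep}\le1-3\kappa .
\]
Integrating \eqref{Eprime} over $J$ now gives
\[
\E((1+\kappa^2)t)\le\big(1+\kappa^2(1-2\kappa)\big)\E(t)+C\delta^2L\le(1+\kappa^2)^{1-\kappa}\E(t)+C\delta(\delta t)^{3/4}.
\]
From now on constants may depend on $\kappa$. We iterate from $t_2$, and use $|\E'|\le C\E/t$ on the last incomplete interval. The result is
\begin{equation}\label{Hbound}
H\lesssim\delta(\delta t)^{1-\kappa}.
\end{equation}

{\bf Step 4: the position of the strings.} On good slices with $\nu t+L\le|s|\le4t$, Proposition \ref{prop:cone} places one center within $2r$ of each of $\pm\zi$. By \eqref{goodbad} and \eqref{mH}, $W\lesssim\delta L+H$ throughout this range.

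For $|s|\le\nu t+L$, where $\zeta=1$, consider
\[
M_\pm^{\rm out}(s)=\int(x\mp\zo)\,\chi_0\Big(\frac{x\mp\zo}{3\kappa\ell}\Big)\,\omega_{12}\,dx .
\]
At $s=\nu t+L$ these are $O(\delta L+H)$. By \eqref{transport}, Lemma \ref{lem:J}(i), \eqref{slice} and Cauchy--Schwarz, their total variation is $O(\sqrt{Ht})$. Also $\delta L+H\lesssim\sqrt{Ht}$. On good slices, \eqref{boot3} ensures that $M^{\rm out}_\pm/\pi$ is the displacement of a center from $\pm\zo$, up to $O(1)$. Since $|z^*-\zo|\lesssim\delta L$ here, a second use of \eqref{goodbad} gives
\[
\sup_{|s|\le4t}W\lesssim\sqrt{Ht}\lesssim(\delta t)^{1-\kappa/2}.
\]
As $\delta t\ge\Lambda^2$, this and \eqref{Hbound} improve \eqref{boot3}. So both estimates hold for all $t\ge t_2$.

It remains to bound $\int\rho^*$. The part $|s|\le\nu t+L$ is $O(H)$ by Lemma \ref{lem:J}(ii). For $\nu t+L\le|s|\le4t$, Proposition \ref{prop:cone} controls $\chi\rho^*$. Together with Lemma \ref{lem:J}(i), it also gives
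\[
\int(1-\chi)e\,dx\le2\int(1-\chi)\,\omega_{12}\,dx+Cm\lesssim t^{-40}+m .
\]
We conclude by \eqref{mH} and \eqref{Hbound}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
Proposition \ref{prop:ext} covers all points with $-\tau\le t\le-t_1$, and all points with $t\ge t_2$ and $|s|\ge4t$. Its bound on the excess is summable over unit intervals in $s$. Proposition \ref{prop:coll} covers $-t_1\le t\le t_2$, and Proposition \ref{prop:after} covers the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The surface $\Sigma$ is a cone. By \eqref{main1}, the rescaled component $\omega_{12}$ therefore converges to $\pi(\delta_{z^*}+\delta_{-z^*})\,dt\,ds$ in distributions. The rescaled excess $\rho^*$ tends to zero in $L^1_{\rm loc}$. For $t\ge t_2$ this is \eqref{main2}, and for $t\le-t_1$ it follows from Proposition \ref{prop:ext}. The remaining time interval shrinks to a point, and on it the energy per unit length is bounded.

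Since $0\le e\le2\omega_{12}+C\rho^*$, the rescaled energies are locally bounded, and every weak limit is dominated by a multiple of $d\sigma$. In particular such a limit gives no mass to the kinks or to the complement of $\Sigma$. Near each flat piece of $\Sigma$, Lemma \ref{lem:J}(i) shows that $T$ and $\omega$ have the same limits as for the straight string on that piece. These limits are $-\pi\mathsf P\,d\sigma$ and $\pi\mathsf n\,d\sigma$.
\end{proof}

\appendix

\section{Auxiliary lemmas}

\subsection{Proof of Lemma \ref{lem:tube}}

Fix $\uu\in\cM$, in a smooth gauge. Let $\mathcal X$ be the space of $V=(\varphi,\beta)\in L^2$ with $\varphi\in L^4$. The map $Q$ is a bounded quadratic map from $\mathcal X$ to $L^{4/3}$. The right inverse $\DD^{-1}$ is bounded from $L^{4/3}\subset H^{-1}$ to $L^2$, as in the proof of Lemma \ref{lem:newton}. By local elliptic estimates it is also bounded into $L^4$. All bounds are uniform in $\uu$, and $T_\uu\cM\subset\mathcal X$. So for small $V_T\in T_\uu\cM$ the equation
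\begin{equation}\label{graph}
V=V_T-\DD^{-1}Q(V)
\end{equation}
has a unique small solution in $\mathcal X$, analytic in $V_T$.

Suppose that $\uu+V\in\cM$ with $\|V\|$ small. Then $\bar D\varphi=-(\Phi+\varphi)\beta$ with $|\Phi+\varphi|\le1$, so $\|\varphi\|_{L^4}\lesssim\|V\|$. Hence $V$ is one of the solutions of \eqref{graph}. Conversely, for $V_T\in\ker\DD$ the solution is smooth and gives a vortex. By the inverse function theorem, the gauge transforms of these vortices by small $\chi\in H^1$ realize every small $V_T$.

Thus $\cM$ is, in $L^2$-balls of a fixed radius, a graph over its tangent space with uniformly bounded derivatives. The tubular neighborhood theorem in Hilbert space gives $\pi_\cM$ and the formula for $d\pi_\cM$.

The difference $\tilde u$ is orthogonal to $T_\uu\cM$. The divergence and curl of its $1$-form part are therefore in $L^2$, and it follows that $\tilde u\in H^1$. Moreover $\tilde u=\DD_\uu^{-1}(\B(u)-Q(\tilde u))$. So $\|\tilde u\|_{H^1}\lesssim\|\B(u)\|+\|\tilde u\|\,\|\tilde u\|_{H^1}$, and the last term can be absorbed. Finally $\|\ff(u)-\ff(\uu)\|\lesssim\|\tilde u\|_{H^1}+\|\tilde u\|_{L^4}^2\lesssim\|\tilde u\|_{H^1}$. \qed

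\subsection{Proof of Lemma \ref{lem:CZ}}

By scaling we may fix $Q$. If the lemma fails, there is a sequence with
\[
\int_{2Q}\bar e_n=1,\qquad\int_{2Q}|h_n|\to0,\qquad|S_n|\to0,\qquad\int_{S_n}\bar e_n\ge\ep .
\]
Extend $h_n$ by zero. Then $\bar e_n+i\bar p_n=G_n+\mathcal Sh_n$, where $G_n$ is holomorphic in $2Q$ and $\mathcal S=(\pp_t+i\pp_1)^{-1}\pp_1$ is a Calder\'on--Zygmund operator. We have $\mathcal Sh_n\to0$ in distributions, and also in measure by the weak type $(1,1)$ inequality. The functions $G_n$ are bounded as distributions, so a subsequence converges locally uniformly to some $G_\infty$. Thus the nonnegative functions $\bar e_n$ converge to $\Re G_\infty$ both in measure and in distributions. By Scheff\'e's lemma they converge in $L^1(Q)$. This contradicts $|S_n|\to0$. \qed

\subsection{Proof of Lemma \ref{lem:equi}}

Fix $R$ large, and suppose that no $C_\ep$ works. Then there are solutions with
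\[
E_n:=\int_{B_R}e\to0,\qquad\int_{B_R}e^\sharp=o(E_n),\qquad\int_{B_1}e\ge\ep R^{-4}E_n .
\]
In the Euclidean Coulomb gauge on $B_R$ we have $\|A\|_{H^1}\le C_R\sqrt{E_n}$. Since $H^1\subset L^4$, we also have $\|\Phi-1\|_{H^1}\le C_R\sqrt{E_n}$ after a constant change of phase. Write $(\Phi-1,A)=\sqrt{E_n}\,(\varphi_n,a_n)$. Along a subsequence, $(\varphi_n,a_n)\to(\varphi,a)$ weakly in $H^1$ and strongly in $L^2$.

The convergence of the normalized fields $\ff/\sqrt{E_n}$ is strong in $L^2_{\rm loc}$. The components occurring in $e^\sharp$ tend to zero. For the others, let $\chi$ be a cutoff. Testing the first equation of \eqref{AHM} with $\chi^2(\varphi_n-\varphi)$ gives strong convergence of $D_2\Phi$ and $D_3\Phi$. Testing the second equation with the components $2,3$ of $\chi^2(a_n-a)$ gives that of $F_{23}$, and testing it with the components $0,1$ gives that of $F_{01}$. In each case the other principal terms contain a factor from $e^\sharp$. The nonlinear terms are controlled by the $L^4$ bounds and carry an extra factor $\sqrt{E_n}$.

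The limit solves the linearized equations. So $\Re\varphi$ and the components of $a-d\Im\varphi$ solve the Klein--Gordon equation of mass one. Since $e^\sharp$ vanishes in the limit, they are independent of $t$ and $x_1$. They therefore solve $(\pp_2^2+\pp_3^2-1)\phi=0$, with $L^2(B_R)$ norms bounded by an absolute constant. Hence the limiting energy in $B_1$ is at most $Ce^{-cR}$. For $R$ large this is less than $\ep R^{-4}$, a contradiction. \qed

\end{document}
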